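\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,esint}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
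\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Large and moderate deviations in stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines, on the exponential scale, the probability that the solution of an elliptic boundary value problem with a random diffusion tensor deviates from its expectation. The tensor is a local function of independent variables at distance $\eps$, and the dimension and the contrast are arbitrary. On bounded Lipschitz domains, the solution operator satisfies a large deviation principle with speed $\eps^{-d}$. The rate function is the integral of an effective entropy of a deterministic diffusion tensor. On convex domains, the Gaussian approximation of macroscopic quantities is shown to give the exact exponent for all deviations between the order $\eps^{d/2}$ of the central limit theorem and order one. The two regimes match.
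\end{abstract}

\section{Introduction}

Homogenization replaces a heterogeneous medium by a simpler one with nearly the same macroscopic behaviour. The standard example is the diffusion problem
\begin{equation*}
-\ddiv(\bA_\eps\nabla\bu_\eps)=f
\end{equation*}
in a bounded domain $D\subseteq\R^d$, where the random tensor $\bA_\eps$ decorrelates at a small distance $\eps$. As $\eps$ tends to zero, $\bA_\eps$ can be replaced by a deterministic tensor $\bar A$ \cite{Koz79,PV81,DM86}, and optimal rates are known \cite{GO11,GO15,AKM19}. Deterministic models for the expected solution have been studied both analytically \cite{DLP24} and numerically. In particular, Gallistl and Peterseim \cite{GP19} compute a quasilocal model on a coarse mesh, whose a~priori analysis is given in \cite{FGP21}. A deterministic model cannot say how likely it is that an actual sample responds differently. The paper \cite{GP19} closes by asking for intermediate models that retain some of the randomness.

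Two kinds of results address this question. The first are central limit theorems \cite{BSW14,Nol14,GN16,GM16,DGO20}, which describe deviations of the typical size $\eps^{d/2}$. For representative volume elements, they have been extended to Gaussian tail bounds up to a stretched exponentially small additive error \cite{Fis19}. The second are concentration inequalities \cite{AS16,GO15,AKM19,AKL26}, which cover large deviations but give upper bounds with unspecified constants. The exact exponential rate of a deviation of order one is known for $d=1$, where the equation can be integrated \cite{Bal88,BGL11}. To our knowledge, neither the existence of such a rate for $d\geq2$ nor the range of validity of the Gaussian approximation has been established.

This paper settles both questions for coefficients that are local functions of independent random variables. Theorem~\ref{t:ldp} shows that there is a function $I$ on the symmetric matrices such that, for every measurable tensor field $A$,
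\begin{equation}\label{e:intro1}
\PP[\,\bA_\eps\text{ responds like }A\,]\quad\text{behaves like}\quad\exp\Big(-\eps^{-d}\int_D I(A(x))\,dx\Big)
\end{equation}
in the sense of a large deviation principle for the solution operator. The effective stochastic model is therefore local. The function $I$ depends neither on the domain nor on the data. Its value at $M$ is the least entropy per unit volume that is needed to turn the medium into one with homogenized tensor $M$. The exponential rate of a rare event is the value of a deterministic optimal design problem, which can be approximated with piecewise constant tensors on a coarse mesh.

Theorem~\ref{t:gauss} concerns smaller deviations on convex domains, including convex polytopes. Let $X_\eps$ be a macroscopic quantity such as $(g,\bu_\eps)_{L^2(D)}$. Then
\begin{equation}\label{e:intro2}
\eps^d\log\E\exp\big(\eps^{-d}\,t\,(X_\eps-\E X_\eps)\big)=\big(\tfrac12\sigma^2+o(1)\big)t^2\qquad\text{as }(\eps,t)\to(0,0),
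\end{equation}
without any relation between $\eps$ and $t$. The choice $t\approx\eps^{d/2}$ gives the central limit theorem. Larger values of $t$ give the exact Gaussian exponent for every deviation that tends to zero. Theorem~\ref{t:curvature} connects \eqref{e:intro1} with \eqref{e:intro2}: the curvature of $I$ at $\bar A$ is the inverse of the covariance tensor that defines $\sigma^2$.

The proof of \eqref{e:intro1} uses the subadditive quantities of \cite{DM86,AS16,AKM19}. Tiling arguments of a similar kind have led to large deviation principles in first passage percolation \cite{BGS21,DT20,Ver24}. The difficulty in \eqref{e:intro2} is that the exponential weight favours atypical media, for which the usual regularity estimates are not available. We use Marton's coupling \cite{Mar96} to view such a medium as a typical one with a dilute set of defects. The main new step, Proposition~\ref{p:local}, shows that the effect of the defects is local, with an error that is controlled by the relative entropy. Regularity is then only needed for the typical medium.

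\smallskip
The paper is organized as follows. Section~\ref{s:notation} fixes the setting and lists the known results that are used. Section~\ref{s:upscaling} constructs $I$ and proves the large deviation principle. Section~\ref{s:gauss} analyses the Gaussian regime. Examples are given in Section~\ref{s:examples}, and Section~\ref{s:conclusion} comments on what remains open.

\smallskip
We write $a\lesssim b$ if $a\leq Cb$ with a constant that may depend on the dimension, the contrast, the domain, the law of the coefficient and the data, but not on $\eps$ or on auxiliary parameters. The Frobenius product of matrices is $S:M$, and $\fint$ denotes an integral mean. All cubes are parallel to the axes.

\section{Model problem and notation}\label{s:notation}

This section introduces the admissible coefficients, the apparent tensors of a cube and the probability space.

\subsection{Model problem}

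Let $d\geq2$ and let $D\subseteq\R^d$ be a bounded Lipschitz domain. Given $0<\alpha<\beta$, let $\K$ be the set of symmetric matrices with spectrum in $[\alpha,\beta]$, and let $\M(D)$ be the set of measurable maps $A:D\to\K$. For $f\in L^2(D)$, denote by $\G_Af\in H^1_0(D)$ the weak solution of $-\ddiv(A\nabla u)=f$. We equip $\M(D)$ with the metric
\begin{equation*}
\|\G_A-\G_B\|_{L^2(D)\to L^2(D)}.
\end{equation*}
Convergence in this metric is $G$-convergence, and $\M(D)$ is compact. Moreover, $G$-convergence implies the convergence of the solutions and energies of Dirichlet and Neumann problems on every Lipschitz subdomain; see \cite{Spa68,JKO94,Tar09}. Meyers' estimate \cite{Mey63} provides an exponent $\kappa_0>0$ with
\begin{equation}\label{e:meyers}
\|\G_A-\G_B\|_{L^2(D)\to L^2(D)}\lesssim\|A-B\|_{L^1(D)}^{\kappa_0}.
\end{equation}

\subsection{Apparent tensors}

For a cube $Q$ and $A\in\M(Q)$, define symmetric matrices $a=a(Q,A)$ and $b=b(Q,A)$ by
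\begin{align*}
p\cdot ap&:=\min_{v\in H^1_0(Q)}\fint_Q(p+\nabla v)\cdot A(p+\nabla v)\,dx,\\
p\cdot bp&:=\max_{v\in H^1(Q)}\fint_Q(2p\cdot\nabla v-\nabla v\cdot A\nabla v)\,dx.
\end{align*}
They are continuous under $G$-convergence and satisfy $a\leq\fint_QA$ and $a^{-1}\leq b\leq\fint_QA^{-1}$. Their distance to $M\in\K$ is measured by
\begin{equation*}
J(Q,A,M):=M^{-1}:a(Q,A)+M:b(Q,A)-2d.
\end{equation*}
This quantity is bounded and uniformly Lipschitz in $M$. The preceding inequalities give
\begin{equation}\label{e:Jbounds}
|a(Q,A)-M|^2\lesssim J(Q,A,M)\lesssim\fint_Q|A-M|\,dx.
\end{equation}
They also show that $a(Q,A)\to A(x)$ when $Q$ shrinks to a Lebesgue point $x$ of $A$. Let $Q_i\subseteq Q$ be disjoint cubes. Gluing the minimizers for $a$ and restricting the maximizer for $b$ yields the subadditivity
\begin{equation}\label{e:subadd}
|Q|\,J(Q,A,M)\leq\sum_i|Q_i|\,J(Q_i,A,M)+C\,\Big|Q\setminus\bigcup_iQ_i\Big|.
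\end{equation}

\subsection{Stochastic setting}\label{ss:setting}

Let $\mu$ be a probability measure on a Polish space $\Omega_0$, and let $\omega=(\omega_z)_{z\in\Z^d}$ have the product law $\PP=\mu^{\otimes\Z^d}$. Given a measurable map $\mathsf a$ with values in $\K$, set
\begin{equation*}
\bA(x):=\mathsf a\big(x-z,(\omega_{z+y})_{y\in\{-1,0,1\}^d}\big)\quad\text{for }x\in z+[0,1)^d,\qquad\bA_\eps:=\bA(\cdot/\eps),
\end{equation*}
where $0<\eps\leq1$. This covers independent values on the cells of a periodic mesh, as in \cite[Section~2.3]{GP19}, as well as Poisson inclusions of bounded size. The variable $\omega_z$ influences $\bA$ only in $z+(-1,2)^d$. For an integer $L\geq3$, the restriction of $\bA$ to the cube
\begin{equation*}
\square_L:=(1,L-1)^d
\end{equation*}
depends only on the variables in the \emph{block} $\{0,\dots,L-1\}^d$.

If $\QQ$ is a law of finitely many of the $\omega_z$, then $\Ent(\QQ)$ denotes its relative entropy with respect to the product of the measures $\mu$. If $\QQ$ is a shift-invariant law of $\omega$ and $\QQ_L$ is its marginal on the block, the specific entropy is $h(\QQ):=\lim_{L}L^{-d}\Ent(\QQ_L)$. The limit exists by superadditivity.

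Two results from stochastic homogenization will be used.
\begin{itemize}
\item[(H1)] \emph{Homogenization} \cite{Koz79,PV81,DM86}. For every shift-invariant ergodic law $\QQ$ there is $\bar A(\QQ)\in\K$ such that $\bA_\eps\to\bar A(\QQ)$ in $\M(D)$, $\QQ$-almost surely. In particular, $J(\square_L,\bA,\bar A(\QQ))\to0$ in $\QQ$-probability. We write $\bar A:=\bar A(\PP)$.
\item[(H2)] \emph{Large-scale Lipschitz estimate} \cite{AS16}, \cite[Theorem~3.3]{AKM19}. Under $\PP$ there are identically distributed random variables $\mathcal X_z\geq2\sqrt d$, $z\in\Z^d$, with finite moments of all orders such that every $\bA$-harmonic function $v$ on $B_R(z)$ satisfies
\begin{equation*}
\fint_{B_r(z)}|\nabla v|^2\,dx\lesssim\fint_{B_R(z)}|\nabla v|^2\,dx\qquad\text{for }\mathcal X_z\leq r\leq R.
\end{equation*}
\end{itemize}

\section{Upscaling of the probability law}\label{s:upscaling}

This section defines the effective entropy and shows that it governs all deviations of order one.

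\subsection{The effective entropy}

\begin{definition}[effective entropy]\label{d:I}
For $M\in\K$ and $\delta>0$, let $\mathcal E_L(M,\delta)$ be the event $\{J(\square_L,\bA,M)<\delta\}$. Define
\begin{equation*}
I_\delta(M):=\inf_{L\geq\max\{3,1/\delta\}}\Big(-L^{-d}\log\PP[\mathcal E_L(M,\delta)]\Big),\qquad I(M):=\sup_{\delta>0}I_\delta(M).
\end{equation*}
Outside $\K$ we set $I:=+\infty$.
\end{definition}

The numbers $I_\delta(M)$ increase as $\delta$ decreases. Since $J$ is Lipschitz in $M$, there is $c>0$ with
\begin{equation}\label{e:lsc}
I_\delta(M')\geq I_{2\delta}(M)\qquad\text{whenever }|M-M'|\leq c\delta.
\end{equation}
Hence $I$ is lower semicontinuous. We shall also use the following consequence of \eqref{e:subadd}. Let $L\geq\max\{3,1/\delta\}$ and let $U$ be a cube with side length at least $L/\delta$. The \emph{tiles} of $U$ are the cubes $Lk+\square_L$, $k\in\Z^d$, with $Lk+[0,L]^d\subseteq\overline U$. There are at most $|U|/L^d$ of them, and the coefficients in different tiles are independent. With a fixed constant $C_1$,
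\begin{equation}\label{e:tiling}
J(Q,\bA,M)<\delta\ \text{ for all tiles }Q\text{ of }U\quad\Longrightarrow\quad J(U,\bA,M)<C_1\delta.
\end{equation}

Given a law $\nu$ of the variables in the block $\{0,\dots,L-1\}^d$, place independent copies of $\nu$ on all translates of the block by $L\Z^d$. A uniformly distributed shift turns this law into an ergodic law $\QQ^\nu$. Convexity of the entropy gives $h(\QQ^\nu)\leq L^{-d}\Ent(\nu)$. We abbreviate $\bar A(\nu):=\bar A(\QQ^\nu)$.

\begin{proposition}[properties of the effective entropy]\label{p:I}
Let $M\in\K$.
\begin{itemize}
\item[(i)] $I(M)=\lim_{\delta\to0}\limsup_{N\to\infty}\big(-N^{-d}\log\PP[\mathcal E_N(M,\delta)]\big)$, and the same holds with $\liminf$ in place of $\limsup$.
\item[(ii)] $I(M)=0$ if and only if $M=\bar A$.
\item[(iii)] Every ergodic law satisfies $I(\bar A(\QQ))\leq h(\QQ)$, and
\begin{equation*}
I(M)=\lim_{\delta\to0}\ \inf\big\{h(\QQ):\QQ\text{ ergodic},\ |\bar A(\QQ)-M|<\delta\big\}.
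\end{equation*}
\end{itemize}
\end{proposition}

\begin{proof}
(i) The lower limit in $N$ is at least $I_\delta(M)$ by definition. By \eqref{e:tiling} and independence,
\begin{equation*}
\PP[\mathcal E_N(M,C_1\delta)]\geq\PP[\mathcal E_L(M,\delta)]^{(N/L)^d}
\end{equation*}
for every admissible $L$ and all large $N$. Thus the upper limit with parameter $C_1\delta$ is at most $I_\delta(M)$.

(ii) By (H1), $I(\bar A)=0$. Let $M\neq\bar A$. By \eqref{e:Jbounds} there is $\kappa>0$ such that, for all small $\delta$, the event $\mathcal E_N(M,\delta)$ implies $J(\square_N,\bA,\bar A)\geq\kappa$. Fix $L$ so large that $\E J(\square_L,\bA,\bar A)\leq\kappa/4$ and that, for large $N$, the part of $\square_N$ outside the tiles contributes at most $(\kappa/4)|\square_N|$ to \eqref{e:subadd}. The event then forces the average of $J(\cdot,\bA,\bar A)$ over the tiles to exceed its mean by $\kappa/2$. Hoeffding's inequality bounds its probability by $\exp(-cN^d)$, with $c>0$ independent of $\delta$. Hence $I(M)\geq c$.

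(iii) Every event $\mathcal E$ that depends on the block satisfies
\begin{equation*}
\QQ[\mathcal E]\log(1/\PP[\mathcal E])\leq\Ent(\QQ_L)+\log2.
\end{equation*}
For $\mathcal E=\mathcal E_L(\bar A(\QQ),\delta)$, (H1) gives $\QQ[\mathcal E]\to1$ as $L\to\infty$. This proves $I(\bar A(\QQ))\leq h(\QQ)$. By lower semicontinuity, $I(M)$ is at most the stated limit.

Conversely, let $I(M)<\infty$ and choose an admissible $L$ with $-L^{-d}\log\PP[\mathcal E_L(M,\delta)]\leq I(M)+\delta$. Let $\nu$ be the law of the block conditioned on this event. Then $\Ent(\nu)=-\log\PP[\mathcal E_L(M,\delta)]$, so that $h(\QQ^\nu)\leq I(M)+\delta$. Finally, \eqref{e:tiling} and \eqref{e:Jbounds} give $|\bar A(\nu)-M|\lesssim\sqrt\delta$.
\end{proof}

\subsection{The large deviation principle}

For $A\in\M(D)$ define
\begin{equation*}
\I(A):=\int_DI(A(x))\,dx.
\end{equation*}
Let $\T_H$ be finite partitions of $D$ into sets of positive measure and diameter at most $H$. Denote by $P_0(\T_H)$ the piecewise constant elements of $\M(D)$.

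\begin{lemma}\label{l:sampling}
If $\I(A)<\infty$, there are $A_H\in P_0(\T_H)$ with $A_H\to A$ in $L^1(D)$ and $\I(A_H)\to\I(A)$ as $H\to0$.
\end{lemma}

\begin{proof}
The function $\Phi:=(A,I(A))$ is integrable. By density of the continuous functions,
\begin{equation*}
\sum_{T\in\T_H}\fint_T\int_T|\Phi(x)-\Phi(y)|\,dx\,dy\to0.
\end{equation*}
Choose $y_T\in T$ such that the inner integral does not exceed its mean, and set $A_H|_T:=A(y_T)$.
\end{proof}

\begin{theorem}[large deviations]\label{t:ldp}
Let $D$ be a bounded Lipschitz domain. The functional $\I$ is lower semicontinuous on $\M(D)$ and vanishes only at the constant field $\bar A$. Every closed set $\mathcal F$ and every open set $\mathcal O$ in $\M(D)$ satisfy
\begin{equation*}
\limsup_{\eps\to0}\eps^d\log\PP[\bA_\eps\in\mathcal F]\leq-\inf_{\mathcal F}\I,\qquad
\liminf_{\eps\to0}\eps^d\log\PP[\bA_\eps\in\mathcal O]\geq-\inf_{\mathcal O}\I.
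\end{equation*}
\end{theorem}

\begin{proof}
The statement on the zeros is Proposition~\ref{p:I}(ii). Since $\M(D)$ is compact, the other assertions follow from \cite[Theorem~4.1.11]{DZ98} once we show for each $A\in\M(D)$ that
\begin{equation}\label{e:ldplocal}
\inf_{\mathcal O\ni A}\limsup_{\eps\to0}\eps^d\log\PP[\bA_\eps\in\mathcal O]\leq-\I(A)\leq\inf_{\mathcal O\ni A}\liminf_{\eps\to0}\eps^d\log\PP[\bA_\eps\in\mathcal O].
\end{equation}
The infima run over open neighbourhoods of $A$. Let $\mathcal Q_r$ be the set of dyadic cubes of side length $r$ that are contained in $D$.

\emph{Upper bound.} Fix $\delta>0$. For $Q\in\mathcal Q_r$ let $M_Q:=\fint_QA$, and let $Q'$ be the concentric cube of side length $(1-c\delta)r$. By \eqref{e:subadd} we can choose $c$ such that
\begin{equation}\label{e:enlarge}
J(U,B,M_Q)\leq J(Q',B,M_Q)+\delta/2
\end{equation}
for all $B\in\M(D)$ and all cubes $U$ with $Q'\subseteq U\subseteq Q$. Call $Q$ good if $J(Q',A,M_Q)<\delta/2$. The set
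\begin{equation*}
\mathcal O:=\{B\in\M(D):J(Q',B,M_Q)<\delta/2\text{ for all good }Q\}
\end{equation*}
is an open neighbourhood of $A$. In each $Q$, choose a cube $\eps(z+[0,N]^d)\subseteq\overline Q$ with $z\in\Z^d$ and $N$ maximal. For small $\eps$, the cube $U=\eps(z+\square_N)$ contains $Q'$. By \eqref{e:enlarge}, $\bA_\eps\in\mathcal O$ implies $J(U,\bA_\eps,M_Q)<\delta$ for every good $Q$. These events are independent, and by Definition~\ref{d:I} their probabilities are at most $\exp(-N^dI_\delta(M_Q))$. Therefore
\begin{equation*}
\limsup_{\eps\to0}\eps^d\log\PP[\bA_\eps\in\mathcal O]\leq-\sum_{Q\text{ good}}|Q|\,I_\delta(M_Q).
\end{equation*}
Let $x$ be a Lebesgue point of $A$ that lies on no dyadic face. For all small $r$, the cube $Q\ni x$ is good by \eqref{e:Jbounds}, and $I_\delta(M_Q)\geq I_{2\delta}(A(x))$ by \eqref{e:lsc}. By Fatou's lemma, the left-hand side of \eqref{e:ldplocal} is at most $-\int_DI_{2\delta}(A)\,dx$. Monotone convergence as $\delta\to0$ proves the first inequality.

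\emph{Lower bound.} Let $\I(A)<\infty$, let $\mathcal O\ni A$ be open and let $\eta>0$. Apply Lemma~\ref{l:sampling} to the dyadic partition of $D$ and use \eqref{e:meyers}. We obtain $r$ and matrices $M_Q$, $Q\in\mathcal Q_r$, such that
\begin{equation*}
\sum_Q|Q|\,I(M_Q)\leq\I(A)+\eta
\end{equation*}
and such that every $B\in\M(D)$ with $B|_Q=M_Q$ for all $Q\in\mathcal Q_r$ belongs to $\mathcal O$.

We claim that there is $\delta>0$ for which the condition
\begin{equation}\label{e:criterion}
J(U,B,M_Q)<C_1\delta\quad\text{for all }Q\in\mathcal Q_r\text{ and all cubes }U\subseteq Q\text{ of side length}\geq\delta r
\end{equation}
implies $B\in\mathcal O$. Otherwise compactness yields a limit $B\notin\mathcal O$ with $J(U,B,M_Q)=0$ for all cubes $U\subseteq Q$. Then $a(U,B)=M_Q$ for all such $U$. Hence $B=M_Q$ almost everywhere in $Q$, a contradiction.

For each $Q$, choose an admissible $L=L_Q$ with $\PP[\mathcal E_L(M_Q,\delta)]\geq\exp(-L^d(I(M_Q)+\eta))$. Consider the event that, for every $Q$, all tiles of $\eps^{-1}Q$ satisfy $J(\cdot,\bA,M_Q)<\delta$. For small $\eps$ it implies \eqref{e:criterion} for $B=\bA_\eps$, by \eqref{e:tiling}. By independence, its probability is at least
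\begin{equation*}
\exp\Big(-\eps^{-d}\sum_Q|Q|\,(I(M_Q)+\eta)\Big).
\end{equation*}
Since $\eta$ is arbitrary, this proves the second inequality in \eqref{e:ldplocal}.
\end{proof}

\begin{corollary}[coarse-scale model for rare events]\label{c:design}
Let $f\in L^2(D)$. The solution $\bu_\eps=\G_{\bA_\eps}f$ satisfies the large deviation principle in $L^2(D)$ with speed $\eps^{-d}$ and rate function $v\mapsto\inf\{\I(A):\G_Af=v\}$. For every continuous $\Phi:L^2(D)\to\R$,
\begin{align*}
\lim_{\eps\to0}\eps^d\log\E\exp\big(\eps^{-d}\Phi(\bu_\eps)\big)
&=\max_{A\in\M(D)}\big(\Phi(\G_Af)-\I(A)\big)\\
&=\lim_{H\to0}\ \max_{A_H\in P_0(\T_H)}\big(\Phi(\G_{A_H}f)-\I(A_H)\big).
\end{align*}
\end{corollary}

\begin{proof}
The map $A\mapsto\G_Af$ is continuous on the compact space $\M(D)$. The contraction principle and Varadhan's lemma \cite[Theorems~4.2.1 and 4.3.1]{DZ98} give the first two assertions. The last identity follows from Lemma~\ref{l:sampling} and \eqref{e:meyers}.
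\end{proof}

\section{Analysis of the Gaussian regime}\label{s:gauss}

This section determines the probability of deviations that vanish with $\eps$. From now on, $D$ is bounded and convex.

For $f\in L^\infty(D)$ and $p\in\R^d$, let $\ell_p(x):=p\cdot x$ and consider the energy
\begin{equation}\label{e:energy}
W_\eps(f,p):=\min_{v\in\ell_p+H^1_0(D)}\int_D(\nabla v\cdot\bA_\eps\nabla v-2fv)\,dx.
\end{equation}
The minimizer is denoted by $\bu_\eps$, and $\bar u$ is the minimizer for the tensor $\bar A$. Since $D$ is convex, a barrier argument and the interior gradient estimate show that $\nabla\bar u$ is bounded. It is also continuous in $D$.

\begin{definition}[observable]
An observable is a finite sum $X_\eps=\sum_jc_jW_\eps(f_j,p_j)$ with $c_j\in\R$. Its homogenized sensitivity is $\Sigma:=\sum_jc_j\nabla\bar u_j\otimes\nabla\bar u_j$.
\end{definition}

Since $W_\eps(f,0)=-(f,\G_{\bA_\eps}f)_{L^2(D)}$, polarization shows that $(g,\G_{\bA_\eps}f)_{L^2(D)}$ is an observable for all bounded $f$ and $g$. Its sensitivity is $\Sigma=-\sym(\nabla\G_{\bar A}f\otimes\nabla\G_{\bar A}g)$. On $D=(0,1)^d$, the quantity $S:a(D,\bA_\eps)$ is an observable with $\Sigma=S$ for every symmetric matrix $S$.

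Let $Z_\eps$ be the set of $z\in\Z^d$ for which $C_z:=D\cap\eps(z+(-1,2)^d)$ is not empty. Observables depend only on the variables with index in $Z_\eps$. For random variables $(g_z)_{z\in Z_\eps}$ we write
\begin{equation*}
\langle g\rangle:=\eps^d\sum_{z\in Z_\eps}\E g_z.
\end{equation*}

\subsection{A moment bound for the typical medium}

The following lemma is the only place where (H2) is used. Its first step is an iteration in the manner of \cite{AL87}.

\begin{lemma}\label{l:moments}
The minimizer in \eqref{e:energy} and $e_z:=\eps^{-d}\|\nabla\bu_\eps\|_{L^2(C_z)}^2$ satisfy $\langle e^3\rangle\lesssim(\|f\|_{L^\infty(D)}+|p|)^6$.
\end{lemma}

\begin{proof}
Assume $\|f\|_{L^\infty(D)}+|p|\leq1$ and write $u=\bu_\eps$.

\emph{Step 1: decay at the boundary.} Fix $x_0\in\partial D$ and set
\begin{equation*}
m(r):=\sup_{D\cap B_r(x_0)}|u-\ell_p(x_0)|\lesssim1.
\end{equation*}
Let $B_r^+$ be the intersection of $B_r(x_0)$ with a supporting half-space of $D$ at $x_0$. Let $v$ be $\bA_\eps$-harmonic in $B_r^+$ with boundary values $|x-x_0|^2/r^2$. Then $v\geq0$, and $v=1$ on the spherical part of the boundary. The solution with right-hand side $1$ and zero boundary values on $B_r(x_0)$ is bounded by $Cr^2$. For $r\leq1$, the comparison principle therefore gives
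\begin{equation}\label{e:comparison}
|u-\ell_p(x_0)|\leq m(r)\,v+Cr\qquad\text{in }D\cap B_r(x_0).
\end{equation}
The corresponding function $\bar v$ for the tensor $\bar A$ satisfies $\bar v\leq C_0\theta$ on $B_{\theta r}^+$ for $\theta\leq1/2$. Fix $\theta$ with $2C_0\theta\leq\theta^{7/8}$.

Let $r\geq\sqrt d\,\eps$, and let $y_0\in\eps\Z^d$ be a lattice point nearest to $x_0$. There is a fixed open neighbourhood $\mathcal O$ of $\bar A$ in $\M((-2,2)^d)$ such that
\begin{equation*}
\bA_\eps(y_0+r\,\cdot)\in\mathcal O\quad\Longrightarrow\quad v\leq\theta^{7/8}\ \text{ on }B_{\theta r}^+.
\end{equation*}
Indeed, rescale to $r=1$ and consider coefficients that $G$-converge to $\bar A$. Along a subsequence, the centres and orientations of the half-balls converge. By De Giorgi's estimate, the functions $v$ are equicontinuous up to the boundary. Every limit is $\bar A$-harmonic with the prescribed boundary values, so it equals $\bar v$.

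By stationarity and Theorem~\ref{t:ldp}, the condition $\bA_\eps(y_0+r\,\cdot)\in\mathcal O$ fails with probability at most $C\exp(-c(r/\eps)^d)$. A union bound over the radii $\theta^k$ provides a random variable $\mathcal Y\geq\sqrt d$, with all moments bounded uniformly in $x_0$ and $\eps$, such that \eqref{e:comparison} gives
\begin{equation*}
m(\theta^{k+1})\leq\theta^{7/8}m(\theta^k)+C\theta^k\qquad\text{whenever }k\geq0\text{ and }\theta^k>\eps\mathcal Y.
\end{equation*}
Iteration yields $m(r)\lesssim(r+\eps\mathcal Y)^{7/8}$ for all $r>0$.

\emph{Step 2: energy in a cell.} For $z\in Z_\eps$ let $R:=\eps+\dist(\eps z,\partial D)$, and let $x_0\in\partial D$ be nearest to $\eps z$. Test the equation with $u-\ell_p$ times the square of a cutoff function. Together with Step~1, this gives
\begin{equation}\label{e:caccioppoli}
R^{-d}\int_{D\cap B_{3\sqrt dR}(x_0)}|\nabla u|^2\,dx\lesssim\mathcal Y^2R^{-1/4}.
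\end{equation}
We claim that
\begin{equation}\label{e:cellbound}
e_z\lesssim\mathcal X_z^d\,\mathcal Y^2R^{-1/4}.
\end{equation}
If $R\leq4\eps\mathcal X_z$, this is immediate from \eqref{e:caccioppoli}. Otherwise, consider the balls $B^j\subseteq D$ with centre $\eps z$ and radii $r_j=2^{-j-1}R$ for $0\leq j\leq k$, where $\eps\mathcal X_z\leq r_k<2\eps\mathcal X_z$. Let $w_j\in H^1_0(B^j)$ solve the equation with right-hand side $f$. Then $\fint_{B^j}|\nabla w_j|^2\,dx\lesssim r_j^2$, and on $B^k\supseteq C_z$ we have
\begin{equation*}
u=(u-w_0)+\sum_{j<k}(w_j-w_{j+1})+w_k.
\end{equation*}
The function $u-w_0$ is $\bA_\eps$-harmonic in $B^0$, and $w_j-w_{j+1}$ is $\bA_\eps$-harmonic in $B^{j+1}$. Applying (H2) to each of them gives $\fint_{B^k}|\nabla u|^2\,dx\lesssim\fint_{B^0}|\nabla u|^2\,dx+1$. With \eqref{e:caccioppoli}, this proves \eqref{e:cellbound}.

Consequently $\E e_z^3\lesssim R^{-3/4}$. The assertion follows because $\dist(\cdot,\partial D)^{-3/4}$ is integrable near $\partial D$.
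\end{proof}

\subsection{Atypical media as dilute perturbations}

Let $\QQ$ be a law of $(\omega_z)_{z\in Z_\eps}$ with finite entropy, and set
\begin{equation*}
\sh:=\eps^d\Ent(\QQ).
\end{equation*}
Part (a) of the next lemma is due to Marton \cite{Mar96}. We recall her construction because we need the additional property (b).

\begin{lemma}[coupling]\label{l:coupling}
There are $\omega$ with law $\PP$, $\omega'$ with law $\QQ$ and a random set $\D\subseteq Z_\eps$ of defects such that $\omega_z=\omega_z'$ for $z\notin\D$ and the following holds.
\begin{itemize}
\item[(a)] For nonnegative functions $g_z$ of $\omega$,
\begin{equation*}
\eps^d\,\E\sum_{z\in\D}g_z(\omega)\leq\sqrt{2\sh\langle g^2\rangle}.
\end{equation*}
\item[(b)] Let $\mathcal N_L$ be the number of pairs of distinct defects that lie in the same block $Lk+\{0,\dots,L-1\}^d$, $k\in\Z^d$. For every $\vartheta>0$,
\begin{equation*}
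\eps^d\,\E\mathcal N_L\lesssim L^d\big(\vartheta\sqrt\sh+\sh/\vartheta\big).
\end{equation*}
\end{itemize}
\end{lemma}

\begin{proof}
Order $Z_\eps$. Let $\pi_z$ be the density with respect to $\mu$ of the $z$th variable under $\QQ$, given that the preceding variables equal $\omega'_{<z}$. Draw $\omega$ with law $\PP$ and construct $\omega'$ successively. With probability
\begin{equation*}
q_z:=(1-\pi_z(\omega_z))_+,
\end{equation*}
declare $z$ a defect and draw $\omega'_z$ from the normalized measure $(\pi_z-1)_+\mu$. Otherwise set $\omega_z':=\omega_z$. Since $\omega_z$ is independent of $\omega'_{<z}$, the conditional law of $\omega'_z$ is $\pi_z\mu$. Hence $\omega'$ has law $\QQ$.

The inequality $(1-s)_+^2\leq2(s\log s-s+1)$ for $s\geq0$ and the chain rule for the entropy give $\langle q^2\rangle\leq2\sh$. Given the whole of $\omega$ and all earlier steps, $z$ is a defect with probability $q_z$. Thus $\E[g_z1_{z\in\D}]=\E[g_zq_z]$, and (a) follows from the Cauchy inequality. For $y<z$ we have
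\begin{equation*}
\PP[y,z\in\D]=\E[1_{y\in\D}\,q_z]\leq\vartheta\,\PP[y\in\D]+\E[q_z^2]/\vartheta.
\end{equation*}
Summation over the pairs in each block and (a) with $g_z=1$ prove (b).
\end{proof}

We next record how the energy responds to the defects. Let $A':=\bA_\eps(\omega')$ and $B:=A'-\bA_\eps(\omega)$, so that $B$ vanishes outside $\bigcup_{z\in\D}C_z$. For $U\subseteq D$ define the quadratic form
\begin{equation}\label{e:Gamma}
\Gamma_U(\tau):=\max_{\phi\in H^1_0(U)}\int_U(2\tau\cdot\nabla\phi-\nabla\phi\cdot A'\nabla\phi)\,dx.
\end{equation}
It satisfies $0\leq\Gamma_U(\tau)\leq\alpha^{-1}\|\tau\|^2_{L^2(U)}$. Let $u$ be the minimizer in \eqref{e:energy} for $\omega$. Inserting $v=u-\phi$ in the problem for $\omega'$ gives the identity
\begin{equation}\label{e:response}
W_\eps(\omega')-W_\eps(\omega)=\int_D\nabla u\cdot B\nabla u\,dx-\Gamma_D(B\nabla u).
\end{equation}

The local approximation of $W_\eps$ is defined as follows. Given $L$, let $Q$ run over the cubes $\eps(Lk+\square_L)$, $k\in\Z^d$, with $\eps(Lk+[0,L]^d)\subseteq\overline D$. With $p_Q:=\fint_Q\nabla\bar u\,dx$, set
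\begin{equation*}
W_{\eps,L}:=\sum_Q|Q|\;p_Q\cdot a(Q,\bA_\eps)p_Q.
\end{equation*}
The terms of this sum are independent. For an observable $X_\eps$, the corresponding linear combination is denoted by $X_{\eps,L}$.

\begin{proposition}[localization under a change of measure]\label{p:local}
Let $X_\eps$ be an observable and let $\eta>0$. For every sufficiently large $L$ there are $C_L$ and $\eps_L>0$ such that $R_\eps:=X_\eps-X_{\eps,L}$ satisfies
\begin{equation*}
|\E_\QQ R_\eps-\E R_\eps|\leq\eta\sqrt\sh+C_L\,\sh
\end{equation*}
for all $\eps\leq\eps_L$ and all laws $\QQ$ with $\sh=\eps^d\Ent(\QQ)<\infty$.
\end{proposition}

\begin{proof}
By linearity it suffices to consider $X_\eps=W_\eps(f,p)$. Write $u=\bu_\eps$.

\emph{Step 1: comparison of the fields under $\PP$.} Let $\phi_Q\in H^1_0(Q)$ be the minimizer in the definition of $p_Q\cdot a(Q,\bA_\eps)p_Q$. Set $F:=p_Q+\nabla\phi_Q$ in each $Q$ and $F:=0$ elsewhere. Define
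\begin{equation*}
r_z:=\eps^{-d}\|\nabla u-F\|_{L^2(C_z)}^2,\qquad\tilde e_z:=\eps^{-d}\big(\|\nabla u\|_{L^2(C_z)}^2+\|F\|_{L^2(C_z)}^2\big).
\end{equation*}
Each $C_z$ meets at most one cube $Q$, namely the one that belongs to the block of $z$. We apply Lemma~\ref{l:moments} in $D$ and, after rescaling, in each $Q$. Since the $p_Q$ are bounded, this gives
\begin{equation}\label{e:third}
\langle r^3\rangle\lesssim\langle\tilde e^3\rangle\lesssim1
\end{equation}
uniformly in $L$ and $\eps$.

The function $w:=\bar u+\sum_Q\phi_Q$ is admissible in \eqref{e:energy}. Therefore
\begin{equation}\label{e:excess}
\alpha\|\nabla(w-u)\|_{L^2(D)}^2\leq\int_D(\nabla w\cdot\bA_\eps\nabla w-2fw)\,dx-W_\eps.
\end{equation}
Let $\eps\to0$ with $L$ fixed. We have $\|w-\bar u\|_{L^2(D)}\lesssim\eps L$ and $\|\nabla w-F\|_{L^2(D)}^2\lesssim L^{-1}+o(1)$. Moreover,
\begin{equation*}
\E\int_DF\cdot\bA_\eps F\,dx\to(1-2/L)^d\int_D\nabla\bar u\cdot\E[a(\square_L,\bA)]\nabla\bar u\,dx.
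\end{equation*}
By (H1), $\E W_\eps$ converges to the homogenized energy. Taking the expectation in \eqref{e:excess} thus gives
\begin{equation*}
\limsup_{\eps\to0}\langle r\rangle\lesssim L^{-1/2}+|\E[a(\square_L,\bA)]-\bar A|.
\end{equation*}
Since $\langle r^2\rangle^2\leq\langle r\rangle\langle r^3\rangle$, we conclude from (H1) and \eqref{e:third} that
\begin{equation}\label{e:rsmall}
\lim_{L\to\infty}\limsup_{\eps\to0}\langle r^2\rangle=0.
\end{equation}

\emph{Step 2: a pathwise estimate.} Take the coupling of Lemma~\ref{l:coupling}. The quantities $u$, $F$, $r_z$, $\tilde e_z$ are evaluated at $\omega$. Set $\tau:=BF$. The identity \eqref{e:response} in each $Q$ reads, after summation,
\begin{equation}\label{e:responseloc}
W_{\eps,L}(\omega')-W_{\eps,L}(\omega)=\int_DF\cdot BF\,dx-\sum_Q\Gamma_Q(\tau).
\end{equation}
The right-hand side of \eqref{e:response} is a bounded quadratic form in the restriction of $\nabla u$ to $\bigcup_{z\in\D}C_z$. By Young's inequality, replacing $\nabla u$ by $F$ changes it by at most
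\begin{equation}\label{e:replace}
C\eps^d\sum_{z\in\D}(\kappa^{-1}r_z+\kappa\tilde e_z)\qquad\text{for any }0<\kappa<1.
\end{equation}
It remains to compare $\Gamma_D(\tau)$ with $\sum_Q\Gamma_Q(\tau)$.

Let $\Gamma_Q^{\mathrm{har}}$ be defined as in \eqref{e:Gamma}, with the maximum taken over the $A'$-harmonic functions in $H^1(Q)$. These functions are orthogonal to $H^1_0(Q)$ in the energy product, and the two spaces together span $H^1(Q)$. Since $\tau$ vanishes outside the cubes $Q$, it follows that
\begin{equation}\label{e:bracket}
0\leq\Gamma_D(\tau)-\sum_Q\Gamma_Q(\tau)\leq\sum_Q\Gamma_Q^{\mathrm{har}}(\tau).
\end{equation}
Let $\eps\rho_z$ be the distance from $C_z$ to the complement of $\bigcup_QQ$. By Caccioppoli's inequality and hole filling \cite{Wid71}, there is $\kappa_1>0$ depending only on $d$ and $\beta/\alpha$ such that every $A'$-harmonic $\phi$ in $Q$ satisfies
\begin{equation*}
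\|\nabla\phi\|_{L^2(C_z\cap Q)}^2\lesssim(1+\rho_z)^{-\kappa_1}\|\nabla\phi\|_{L^2(Q)}^2.
\end{equation*}
If the block of $Q$ contains no defect, then $\tau=0$ in $Q$. If it contains exactly one defect $z$, then $\tau|_Q$ is supported in $C_z$, and
\begin{equation*}
\Gamma_Q^{\mathrm{har}}(\tau)\lesssim\eps^d(1+\rho_z)^{-\kappa_1}\tilde e_z.
\end{equation*}
If it contains at least two, we sum over these defects and use
\begin{equation*}
\Gamma_Q^{\mathrm{har}}(\tau)\lesssim\eps^d\sum_z\tilde e_z\leq\eps^d\sum_z\big(\kappa^{-1}+\tilde e_z1_{\tilde e_z>1/\kappa}\big).
\end{equation*}
There are at most $2\mathcal N_L$ defects in blocks of the last kind. The combination with \eqref{e:response} and \eqref{e:responseloc}--\eqref{e:bracket} proves
\begin{equation}\label{e:pathwise}
|R_\eps(\omega')-R_\eps(\omega)|\lesssim\eps^d\sum_{z\in\D}g_z(\omega)+\kappa^{-1}\eps^d\mathcal N_L,
\end{equation}
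where
\begin{equation*}
g_z:=\kappa^{-1}r_z+\big(\kappa+(1+\rho_z)^{-\kappa_1}+1_{\tilde e_z>1/\kappa}\big)\tilde e_z.
\end{equation*}

\emph{Step 3: conclusion.} H\"older's inequality and \eqref{e:third} give
\begin{equation*}
\langle g^2\rangle\lesssim\kappa^{-2}\langle r^2\rangle+\kappa+\big\langle(1+\rho)^{-6\kappa_1}\big\rangle^{1/3}.
\end{equation*}
The last term tends to zero if first $\eps\to0$ and then $L\to\infty$. In view of \eqref{e:rsmall}, $\langle g^2\rangle\lesssim\kappa$ holds for all sufficiently large $L$ and all $\eps\leq\eps_L$. We take the expectation in \eqref{e:pathwise} and apply Lemma~\ref{l:coupling} with $\vartheta=\kappa^2L^{-d}$. This yields
\begin{equation*}
|\E_\QQ R_\eps-\E R_\eps|\lesssim\sqrt{\kappa\sh}+\kappa^{-3}L^{2d}\,\sh.
\end{equation*}
A sufficiently small $\kappa$, depending on $\eta$, gives the assertion.
\end{proof}

\subsection{Exact Gaussian asymptotics}

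For a bounded random variable $Y$ that depends on $(\omega_z)_{z\in Z_\eps}$, define
\begin{equation*}
\psi_\eps(Y,t):=\eps^d\log\E\exp\big(\eps^{-d}\,t\,(Y-\E Y)\big).
\end{equation*}
As in \cite{BG99}, we pass from entropy bounds to exponential moments by the Gibbs variational principle
\begin{equation}\label{e:gibbs}
\psi_\eps(Y,t)=\sup_\QQ\big(t\,(\E_\QQ Y-\E Y)-\eps^d\Ent(\QQ)\big).
\end{equation}
On the symmetric matrices, let $\sC_L[S]:=L^d\Var(S:a(\square_L,\bA))$. We identify a quadratic form with its symmetric operator, so that $\sC_L[S]=S:\sC_LS$.

\begin{theorem}[Gaussian regime]\label{t:gauss}
The limit $\sC:=\lim_{L\to\infty}\sC_L$ exists. Let $D$ be bounded and convex, let $X_\eps$ be an observable with sensitivity $\Sigma$, and set $\sigma^2:=\int_D\sC[\Sigma(x)]\,dx$. Then
\begin{equation}\label{e:subgauss}
\psi_\eps(X_\eps,t)\lesssim t^2\qquad\text{for all }t\in\R\text{ and }0<\eps\leq1,
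\end{equation}
and
\begin{equation}\label{e:exact}
\lim_{\substack{(\eps,t)\to(0,0)\\t\neq0}}\frac{\psi_\eps(X_\eps,t)}{t^2}=\frac{\sigma^2}2.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{e:response}, each energy satisfies $|W_\eps(\omega')-W_\eps(\omega)|\lesssim\eps^d\sum_{z\in\D}e_z(\omega)$. Lemmas~\ref{l:moments} and \ref{l:coupling}(a) give $|\E_\QQ X_\eps-\E X_\eps|\lesssim\sqrt\sh$. With \eqref{e:gibbs}, this proves \eqref{e:subgauss}.

Let $0<\eta<1$, and let $L$ be large enough for Proposition~\ref{p:local}. For $\eps\leq\eps_L$ and $|t|\leq1/(2C_L)$, that proposition and \eqref{e:gibbs} yield
\begin{equation}\label{e:remainder}
\psi_\eps(R_\eps,t)\leq\sup_{\sh\geq0}\big(|t|\eta\sqrt\sh-\sh/2\big)=\eta^2t^2/2.
\end{equation}
The random variable $\eps^{-d}X_{\eps,L}$ is a sum of $O(\eps^{-d})$ independent terms, each bounded by $CL^d$. A Taylor expansion of their logarithmic moment generating functions, followed by a passage to the limit in the Riemann sum, gives
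\begin{equation}\label{e:blocks}
\lim_{(\eps,t)\to(0,0)}\frac{\psi_\eps(X_{\eps,L},t)}{t^2}=\frac{\sigma_L^2}2,\qquad\sigma_L^2:=(1-2/L)^{2d}\int_D\sC_L[\Sigma(x)]\,dx.
\end{equation}
H\"older's inequality implies
\begin{align*}
\psi_\eps(X_\eps,t)&\leq(1-\eta)\,\psi_\eps\big(X_{\eps,L},t/(1-\eta)\big)+\eta\,\psi_\eps(R_\eps,t/\eta),\\
\psi_\eps\big(X_{\eps,L},(1-\eta)t\big)&\leq(1-\eta)\,\psi_\eps(X_\eps,t)+\eta\,\psi_\eps\big(R_\eps,-(1-\eta)t/\eta\big).
\end{align*}
Let $\lambda_-$ and $\lambda_+$ be the lower and upper limits of $2\psi_\eps(X_\eps,t)/t^2$ as $(\eps,t)\to(0,0)$. They are finite by \eqref{e:subgauss}. From \eqref{e:remainder} and \eqref{e:blocks} we obtain
\begin{equation*}
(1-\eta)(\sigma_L^2-\eta)\leq\lambda_-\leq\lambda_+\leq\frac{\sigma_L^2}{1-\eta}+\eta
\end{equation*}
for all sufficiently large $L$. Since $\eta$ is arbitrary, $\sigma_L^2$ converges and its limit equals both $\lambda_-$ and $\lambda_+$. The particular observables $S:a((0,1)^d,\bA_\eps)$ show that $\sC_L[S]$ converges for every $S$. Hence $\sC$ exists and $\sigma_L^2\to\sigma^2$ for every observable.
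\end{proof}

\begin{corollary}[moderate deviations]\label{c:mdp}
In the setting of Theorem~\ref{t:gauss}, the following holds.
\begin{itemize}
\item[(i)] There is $c>0$ with $\PP[|X_\eps-\E X_\eps|\geq s]\leq2\exp(-cs^2\eps^{-d})$ for all $s>0$ and $0<\eps\leq1$.
\item[(ii)] $\eps^{-d/2}(X_\eps-\E X_\eps)$ converges in law and in all moments to a centred Gaussian with variance $\sigma^2$.
\item[(iii)] If $\sigma>0$, $s_\eps\to0$ and $\eps^{-d/2}s_\eps\to\infty$, then
\begin{equation*}
\lim_{\eps\to0}\frac{\eps^d}{s_\eps^2}\log\PP[\pm(X_\eps-\E X_\eps)\geq s_\eps]=-\frac1{2\sigma^2}.
\end{equation*}
\end{itemize}
\end{corollary}

\begin{proof}
Chernoff's inequality and \eqref{e:subgauss} give (i). The choice $t=\lambda\eps^{d/2}$, $\lambda\in\R$, in \eqref{e:exact} shows that the moment generating functions converge, which proves (ii). The choice $t=\lambda s_\eps$ and the G\"artner--Ellis theorem \cite[Theorem~2.3.6]{DZ98} prove (iii).
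\end{proof}

\begin{remark}[Gaussian model on a coarse scale]
Let $f$ be bounded and $\bu_\eps=\G_{\bA_\eps}f$. Let $\Pi_H$ be the $L^2$ projection onto a fixed finite element space. Every linear functional of $\Pi_H\bu_\eps$ is an observable. By \eqref{e:exact} and the G\"artner--Ellis theorem, $\Pi_H(\bu_\eps-\E\bu_\eps)$ has the same moderate deviations as $\eps^{d/2}\Pi_H\mathbf w$, where
\begin{equation*}
-\ddiv(\bar A\nabla\mathbf w)=\ddiv(\Xi\nabla\bar u)\quad\text{in }D,\qquad\mathbf w=0\quad\text{on }\partial D,
\end{equation*}
and $\Xi$ is a white noise with values in the symmetric matrices and covariance $\sC$. This is the model that \cite{GM16,DGO20} derive for typical fluctuations in the whole space. It thus remains valid for all deviations of size $o(1)$.
\end{remark}

\subsection{Matching of the two regimes}

Denote the Legendre transform of $\frac12\sC$ by $\sC^*(m):=\sup_S(S:m-\frac12\sC[S])$.

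\begin{theorem}[curvature of the effective entropy]\label{t:curvature}
All $M\in\K$ satisfy $|M-\bar A|^2\lesssim I(M)$. For every symmetric matrix $m$,
\begin{equation}\label{e:epi}
\liminf_{t\downarrow0,\ m'\to m}t^{-2}I(\bar A+tm')=\sC^*(m).
\end{equation}
If $\sC$ is positive definite, then
\begin{equation}\label{e:hessian}
I(\bar A+m)=\tfrac12\,m:\sC^{-1}m+o(|m|^2)\qquad\text{as }m\to0.
\end{equation}
\end{theorem}

\begin{proof}
Throughout the proof, $D=(0,1)^d$ and $X_\eps=S:a(D,\bA_\eps)$.

\emph{Lower bounds.} For $\eps=1/(N-2)$, the observable $X_\eps$ has the law of $S:a(\square_N,\bA)$. On $\mathcal E_N(M,\delta)$, the latter is at least $S:M-C|S|\sqrt\delta$ by \eqref{e:Jbounds}. Chernoff's inequality and Proposition~\ref{p:I}(i) give, for $t>0$,
\begin{equation}\label{e:chernoff}
I(M)\geq t\,S:(M-\bar A)-\limsup_{\eps\to0}\psi_\eps(X_\eps,t).
\end{equation}
The constant in \eqref{e:subgauss} is uniform for $|S|=1$. Optimizing over $S$ and $t$ proves the first assertion. With $M=\bar A+tm'$, \eqref{e:chernoff} and \eqref{e:exact} show that the left-hand side of \eqref{e:epi} is at least $\sC^*(m)$. By compactness of the unit sphere, this also gives the lower bound in \eqref{e:hessian}.

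\emph{Upper bounds.} Let $\eta>0$. Choose $L\geq1/\eta$ so large that $|\sC_L-\sC|\leq\eta$ and that Proposition~\ref{p:local} applies to each entry of $a(D,\bA_\eps)$. Let $\nu_S$ be the law on the block whose density is proportional to $\exp(L^dS:a(\square_L,\bA))$. As $S\to0$,
\begin{equation}\label{e:tilt}
\begin{aligned}
L^{-d}\Ent(\nu_S)&=\tfrac12\sC_L[S]+O_L(|S|^3),\\
\E_{\nu_S}a(\square_L,\bA)-\E a(\square_L,\bA)&=\sC_LS+O_L(|S|^2).
\end{aligned}
\end{equation}
We apply Proposition~\ref{p:local} to the law $\QQ$ with independent copies of $\nu_S$ on the blocks and let $\eps\to0$. In the limit, $\sh$ becomes $L^{-d}\Ent(\nu_S)$. The expectations of $a(D,\bA_\eps)$ under $\QQ$ and $\PP$ tend to $\bar A(\nu_S)$ and $\bar A$. The expectations of its local approximation tend to $(1-2/L)^d$ times those of $a(\square_L,\bA)$. For all sufficiently small $S$, \eqref{e:tilt} and Proposition~\ref{p:I}(iii) therefore give
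\begin{equation}\label{e:tiltresult}
|\bar A(\nu_S)-\bar A-\sC S|\lesssim\eta|S|,\qquad I(\bar A(\nu_S))\leq\tfrac12\sC[S]+\eta|S|^2.
\end{equation}
If $\sC^*(m)<\infty$, then $m=\sC S$ and $\sC^*(m)=\frac12\sC[S]$ for some $S$. Applying \eqref{e:tiltresult} to $tS$ and letting first $t$ and then $\eta$ tend to zero completes the proof of \eqref{e:epi}.

The map $S\mapsto\bar A(\nu_S)$ is continuous. Indeed, the blocks for two parameters can be coupled so that they differ with a probability equal to the total variation distance. Meyers' estimate, in the form $|a(D,A)-a(D,B)|\lesssim\|A-B\|_{L^1(D)}^{\kappa_0}$, then bounds the difference of the homogenized tensors.

Now let $\sC$ be positive definite and let $\eta$ be small. For a suitable constant $C$ and all small $m$, \eqref{e:tiltresult} shows that
\begin{equation*}
S\mapsto S+\sC^{-1}\big(\bar A+m-\bar A(\nu_S)\big)
\end{equation*}
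maps the ball $\{|S-\sC^{-1}m|\leq C\eta|m|\}$ into itself. By Brouwer's theorem there is an $S$ in this ball with $\bar A(\nu_S)=\bar A+m$. The second estimate in \eqref{e:tiltresult} gives the upper bound in \eqref{e:hessian}.
\end{proof}

\section{Illustration}\label{s:examples}

Section~\ref{s:upscaling} does not use $d\geq2$. For $d=1$ and independent constant values $\omega_z$ on the cells, $a=b^{-1}$ is the harmonic mean. Cram\'er's theorem then gives
\begin{equation*}
I(M)=\sup_{\lambda\in\R}\big(\lambda/M-\log\E\exp(\lambda/\omega_0)\big),
\end{equation*}
so that Theorem~\ref{t:ldp} reduces to a one-dimensional result of the type found in \cite{Bal88,BGL11}.

For $d\geq2$, consider a checkerboard whose cells take finitely many values, each with probability at least $\mu_0>0$. If $M$ is the homogenized tensor of a periodic arrangement of these values, Proposition~\ref{p:I}(iii) with a Dirac measure $\nu$ gives $I(M)\leq\log(1/\mu_0)$. Conversely, if $I(M)<\infty$, then for every $\delta$ some admissible event $\mathcal E_L(M,\delta)$ is not empty. By \eqref{e:tiling}, a periodic arrangement then has a homogenized tensor within $C\sqrt\delta$ of $M$. The set $\{I<\infty\}$ is therefore the closure of the set of periodic effective tensors, that is, the $G$-closure of the given materials \cite{Tar09}. A formula for $I$ would solve the $G$-closure problem for these materials. The example also shows that the Gaussian description cannot extend to all deviations of order one.

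Finally, consider independent scalar values $\omega_T$ with a common nondegenerate law on the cells $T$ of a periodic mesh. The experiments of \cite{GP19} use a medium of this type on the unit square with $f=1$. For this right-hand side, $W_\eps(f,0)=-\int_D\bu_\eps\,dx$. A standard argument (cf.\ \cite{Nol14}) shows that its variance $\sigma^2$ is positive. The derivative of $W_\eps$ with respect to $\omega_T$ is $\|\nabla\bu_\eps\|_{L^2(T)}^2$. By the energy estimate, this derivative changes by at most a constant factor when $\omega_T$ varies. Hence
\begin{equation*}
\Var W_\eps\geq\sum_T\Var\E[W_\eps\,|\,\omega_T]\gtrsim\sum_T\big(\E\|\nabla\bu_\eps\|_{L^2(T)}^2\big)^2\gtrsim\eps^d.
\end{equation*}
By Corollary~\ref{c:mdp}, the mean value of $\bu_\eps$ in this planar example exceeds its expectation by $s$ with probability
\begin{equation*}
\exp\Big(-(1+o(1))\frac{s^2}{2\sigma^2\eps^2}\Big)\qquad\text{in the whole range }\eps\ll s\ll1.
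\end{equation*}

\section{Conclusive comments}\label{s:conclusion}

On the exponential scale, the macroscopic law of the random diffusion problem is described by one function $I$ of a matrix variable. Its zero is the homogenized tensor, its curvature there is the inverse of the covariance of the Gaussian fluctuations, and its integral determines the probability of rare events. The large deviation principle holds on all bounded Lipschitz domains. The Gaussian regime has been proved on convex domains only. Convexity enters through Lemma~\ref{l:moments} and the boundedness of $\nabla\bar u$. Some restriction is to be expected, because $\sigma^2$ involves fourth powers of homogenized gradients, which need not be integrable near re-entrant corners. We have not quantified the convergence in \eqref{e:exact}. The regularity of $I$ away from $\bar A$ and its efficient computation remain open.

\end{document}
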